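\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Le}[Th]{Lemma}
\newtheorem{St}[Th]{Proposition}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Que}{Question}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title{Cantor's uniqueness theorem fails for square convergence\\
of double trigonometric series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By Cantor's theorem, a trigonometric series that converges to zero everywhere has
zero coefficients. In several variables the same is true for spherical and for
unrestricted rectangular partial sums. The cases of square and of restricted
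rectangular partial sums have remained open. We prove that uniqueness fails in
both. We construct a non-zero double series whose rectangular partial sums
$S_{M,N}$ tend to zero at every point, provided $M\leqslant N\log^\theta N$ and
$N\leqslant M\log^\theta M$ for some $\theta<1$. The series is the product of two
one-dimensional series, which are built in turn at widely separated scales.
\end{abstract}

\section{Introduction}

The uniqueness theory of trigonometric series asks when a series is determined by
its sum. It starts from the following theorem. We write $\T=\R/2\pi\Z$.

\begin{Th}[Cantor \cite{Can}]\label{cantor}
If $\sum_{|n|\leqslant N}c_ne^{inx}\to0$ as $N\to\infty$ for every $x\in\T$, then
$c_n=0$ for all $n$.
\end{Th}

For a double series
\begin{equation}\label{series}
\sum_{(m,n)\in\Z^2}c_{m,n}e^{i(mx+ny)}
\end{equation}
one has to choose the partial sums. The rectangular ones are
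\begin{equation}
S_{M,N}(x,y)=\sum_{|m|\leqslant M}\ \sum_{|n|\leqslant N}c_{m,n}e^{i(mx+ny)}.
\end{equation}

\begin{Def}
The series \eqref{series} converges to zero at the point $(x,y)$
\begin{enumerate}[1)]
\item by squares, if $S_{N,N}(x,y)\to0$ as $N\to\infty$;
\item restrictedly rectangularly, if for every $R\geqslant1$ we have
$S_{M,N}(x,y)\to0$ as $\min(M,N)\to\infty$ with $R^{-1}\leqslant M/N\leqslant R$;
\item unrestrictedly rectangularly, if $S_{M,N}(x,y)\to0$ as $\min(M,N)\to\infty$.
\end{enumerate}
The definitions on $\T^d$ are analogous, with cubes in place of squares.
\end{Def}

In this paper we show that Theorem~\ref{cantor} does not extend to the first two
kinds of convergence.

\subsection{History}

The surveys \cite{AWsur} and \cite{Ash} give a detailed account of the subject. Two
positive theorems are known.

\begin{Th}[Ash, Freiling, Rinne \cite{AFR}; Tetunashvili \cite{Tet}]\label{rect}
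A trigonometric series on $\T^d$ that converges to zero unrestrictedly
rectangularly at every point has zero coefficients.
\end{Th}

The case $d=2$ is due to Ash and Welland \cite{AWe}.

\begin{Th}[Bourgain \cite{Bou}]\label{sphere}
A trigonometric series on $\T^d$ whose spherical partial sums tend to zero at every
point has zero coefficients.
\end{Th}

Here the case $d=2$ follows from the works of Shapiro \cite{Sha} and Cooke
\cite{Coo}.

The same question for square convergence and for restricted rectangular convergence
is posed in \cite{AWsur,Ash}. To the best of our knowledge, it has not been
answered in any dimension $d\geqslant2$. One difficulty is the absence of a
Cantor--Lebesgue theorem. Ash and Wang \cite{AWcl} showed that the coefficients of
a series converging everywhere in these senses can grow at any subexponential rate.
For double Haar series, the failure of uniqueness under square convergence is known
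(see Plotnikov \cite{Plo}).

The closest negative result for the trigonometric system concerns subsequences of
partial sums.

\begin{Th}[Kozma, Olevskii \cite{KO}]\label{KO}
There exist a non-zero sequence $c_n\to0$ and integers $N_j\to\infty$ such that
$\sum_{|n|\leqslant N_j}c_ne^{inx}\to0$ for every $x\in\T$.
\end{Th}

Regarded as a double series, this example converges to zero along a sparse sequence
of squares. By Theorem~\ref{cantor}, no series in one variable can do so along all
squares.

\subsection{Results}

\begin{Th}\label{square}
Let $d\geqslant2$. There exists a non-zero trigonometric series on $\T^d$ that
converges to zero restrictedly rectangularly at every point. In particular, it
converges to zero by squares (cubes) at every point.
\end{Th}

We obtain this from a stronger statement, in which the rectangles may have unbounded
eccentricity. For $0<\theta<1$ put
\begin{equation}
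\Phi_\theta(t)=t\log^\theta(t+e),\qquad
\Gamma_\theta=\big\{(m,n)\in\Z^2\ \big|\ |m|\leqslant\Phi_\theta(|n|),\
|n|\leqslant\Phi_\theta(|m|)\big\}.
\end{equation}

\begin{Th}\label{main}
There exist sequences $(a_m)_{m\in\Z}$, $(b_n)_{n\in\Z}$ and compact sets
$X,Y\subset\T$ of Hausdorff dimension zero with the following properties. We have
$a_{-m}=\overline{a_m}$, $b_{-n}=\overline{b_n}$ and $a_0b_0\neq0$. For every
$\theta\in(0,1)$, the series \eqref{series} with $c_{m,n}=a_mb_n$ satisfies:
\begin{enumerate}[1.]
\item for every $(x,y)\in\T^2$, $S_{M,N}(x,y)\to0$ as $\min(M,N)\to\infty$ with
$(M,N)\in\Gamma_\theta$;
\item this convergence is locally uniform on $(\T\setminus X)\times(\T\setminus Y)$;
\item $\sum_{(m,n)\in\Gamma_\theta}|c_{m,n}|<\infty$.
\end{enumerate}
\end{Th}

The same series shows that four short flat pieces on the boundary of the summation
domain are enough to destroy uniqueness.

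\begin{Th}\label{flat}
Let $\Omega\subset\R^2$ be a bounded set containing a neighborhood of the origin.
Assume that for some $\delta>0$ it coincides with a rectangle
$\Pi=[-\alpha,\alpha]\times[-\beta,\beta]$, $\alpha,\beta>0$, in the sectors
$|\eta|\leqslant\delta|\xi|$ and $|\xi|\leqslant\delta|\eta|$. Then the series of
Theorem~\ref{main} satisfies
\begin{equation}
\lim_{t\to\infty}\sum_{(m,n)\in t\Omega}c_{m,n}e^{i(mx+ny)}=0
\qquad\text{for every }(x,y)\in\T^2.
\end{equation}
\end{Th}

Cutting four thin caps from a disc and rounding the corners gives such a set. Thus
Theorem~\ref{sphere} fails for some smooth convex domains arbitrarily close to the
disc. We do not claim that the coefficients of our series tend to zero outside
$\Gamma_\theta$; see Question~\ref{q1}.

The scheme of the construction resembles that of Dobronravov's counterexample to an
endpoint uncertainty principle \cite{Dob}. There a Cantor measure is refined
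asynchronously. The mass of one cube is moved onto much smaller cubes while the rest
of the measure is frozen, and the next refinement happens at a far higher frequency.
Each refinement can then be estimated on its own. We let the two coordinates take
turns. At the frequencies where one factor is being refined, the
other is frozen, and its Fourier coefficients are so small that they hide the
refinement. Hiding is possible only where the frozen factor is almost zero. We
therefore give each factor a fine lattice of zeros, and at its next turn we move its
whole mass next to those zeros. As a result, each point is exposed only finitely
many times.

The single refinement step differs from that of \cite{Dob}: it is deterministic and
does not preserve positivity. The idea of making partial sums small on the limiting
support, and using localization elsewhere, appears in \cite{KO}. We also use three
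classical devices: the factors $1-\cos kx$ of Riesz products, convolution powers of
an interval (see \cite[Section~1.3]{Hor}), and displacement of supports by Taylor's
formula. The balance between the last two is the one behind Holmgren's uniqueness
theorem. The proofs do not rely on any of the cited results.

Section~\ref{Pre} fixes the notation. Section~\ref{Ops} describes two operations on
functions of one variable. In Section~\ref{Con} we construct the series and estimate
it. Section~\ref{Pro} contains the proofs of Theorems~\ref{square}, \ref{main} and
\ref{flat}, and Section~\ref{tech} contains the proofs of two technical lemmas.
Section~\ref{Gen} is devoted to generalizations and open questions.

\section{Preliminaries and notation}\label{Pre}

All functions on $\T$ below are infinitely differentiable. We write $A\lesssim B$ if
$A\leqslant CB$ with an absolute constant $C$. A set lies \emph{within $r$} of a set
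$A$ if it is contained in the closed $r$-neighborhood of $A$. Put
\begin{equation}
\hat f(n)=\frac1{2\pi}\int_\T f(x)e^{-inx}\,dx,\qquad
S_Nf(x)=\sum_{|n|\leqslant N}\hat f(n)e^{inx}.
\end{equation}
For a function $F$ on $\T^2$, $S_{M,N}F$ is the rectangular partial sum of its
Fourier series. We use two norms:
\begin{equation}
\|f\|=\sum_n|\hat f(n)|,\qquad \|f\|_*=\sum_n(1+|n|)|\hat f(n)|.
\end{equation}
Both are submultiplicative, and
\begin{equation}\label{basic}
\sup|f|\leqslant\|f\|\leqslant\|f\|_*,\qquad \sup|f'|\leqslant\|f\|_*,\qquad
\sum_{|n|\geqslant t}|\hat f(n)|\leqslant\frac{\|f\|_*}{t}\quad(t>0).
\end{equation}

The function $\Phi_\theta$ is increasing, and $\Phi_\theta(t)/t^2$ is decreasing for
$t>0$. Consequently, for every $N_0>0$,
\begin{equation}\label{phi1}
|m|\leqslant\Phi_\theta(|n|)\quad\Longrightarrow\quad
|m|\min\Big(1,\frac{N_0}{|n|}\Big)^2\leqslant\Phi_\theta(N_0).
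\end{equation}
For $n=0$, minima of this kind are understood to be $1$. We also have
\begin{equation}\label{phi2}
\Phi_\theta(|m|)\leqslant2m^2\qquad\text{for }m\in\Z.
\end{equation}

\begin{Def}
For functions $f$ and $g$ on $\T$, set
\begin{equation}
[f,g]_\theta=\sum_{|m|\leqslant\Phi_\theta(|n|)}|\hat f(m)|\,|\hat g(n)|.
\end{equation}
\end{Def}

This quantity is not symmetric. It omits the pairs in which the frequency of $f$ is
much higher than that of $g$.

\begin{Def}
Let $k\in\mathbb N$ and $0<\ell\leqslant1$. The operator $K_{k,\ell}$ is convolution
with the $k$-th convolution power of the uniform probability measure on
$[-\ell/k,\ell/k]$.
\end{Def}

The support of $K_{k,\ell}f$ lies within $\ell$ of $\supp f$. The multiplier of
$K_{k,\ell}$ satisfies
\begin{equation}\label{sigma}
\sigma_{k,\ell}(n)=\Big(\frac{\sin(\ell n/k)}{\ell n/k}\Big)^k,\qquad
|\sigma_{k,\ell}(n)|\leqslant\min\Big(1,\frac{k}{\ell|n|}\Big)^k.
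\end{equation}
The kernel is a probability measure with mean zero and variance $\ell^2/(3k)$. Hence
$|1-\sigma_{k,\ell}(n)|\leqslant|n|k^{-1/2}$, and
\begin{equation}\label{approx}
\|K_{k,\ell}f-f\|\leqslant k^{-1/2}\|f\|_*.
\end{equation}

\section{About two operations}\label{Ops}

The first lemma explains how one factor hides the other.

\begin{Le}\label{hide}
Let $M,N\geqslant0$ be integers with $M\leqslant\Phi_\theta(N)$. Then for all
$x,y\in\T$
\begin{equation}
|S_Mf(x)\,S_Ng(y)|\leqslant[f,g]_\theta+\|f\|\,|g(y)|.
\end{equation}
\end{Le}

\begin{proof}
We have $|S_Ng(y)|\leqslant|g(y)|+\sum_{|n|>N}|\hat g(n)|$. Multiply this by
$\sum_{|m|\leqslant M}|\hat f(m)|$, and note that $|m|\leqslant M$ and $|n|>N$ imply
$|m|\leqslant\Phi_\theta(|n|)$.
\end{proof}

The first operation moves a function into an arbitrarily small neighborhood of a
lattice. The error it makes at the frequency $m$ is at most a multiple of
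$(e\pi|m|/kL)^k$, plus a small term. It is important that this power does not involve
the size of the neighborhood.

\begin{Le}[Transport]\label{transport}
There is an absolute constant $C_0$ with the following property. Let
$L,k\in\mathbb N$ and $0<\rho\leqslant1$. For every function $u$ there is a function
$v$, real if $u$ is real, such that:
\begin{enumerate}[1.]
\item $\supp v$ lies within $\rho/4$ of $\frac{2\pi}{L}\Z$ and within $\pi/L+\rho$
of $\supp u$;
\item $\|v\|_*\leqslant(C_0/\rho)^{k+2}\|u\|_*$;
\item there are non-negative sequences $\gamma$ and $\alpha$ with
$\sum\gamma(m)\leqslant k^{-1/2}\|u\|_*$ and
$\sum\alpha(m)\leqslant C_0\rho^{-2}\|u\|_*$ such that
\begin{equation}
|\hat v(m)-\hat u(m)|\leqslant\gamma(m)+\alpha(m)\Big(\frac{e\pi|m|}{kL}\Big)^k
\qquad\text{for all }m\in\Z.
\end{equation}
\end{enumerate}
\end{Le}

The second operation creates a lattice of zeros and makes the Fourier coefficients
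decay like a high power.

\begin{Le}[Puncturing]\label{puncture}
Let $k\in\mathbb N$ and $0<\ell\leqslant1$. For a function $v$, set
$u(y)=(1-\cos ky)K_{2k,\ell}v(y)$. Then:
\begin{enumerate}[1.]
\item $u$ vanishes on $\frac{2\pi}{k}\Z$, and $\supp u$ lies within $\ell$ of
$\supp v$;
\item $\|u\|\leqslant2\|v\|$ and $\|u\|_*\leqslant(k+2)\|v\|_*$;
\item $\sum_{|n|\leqslant k/2}|\hat u(n)-\hat v(n)|\leqslant4k^{-1/2}\|v\|_*$;
\item there is a non-negative sequence $\beta$ with $\sum\beta(n)\leqslant2\|v\|$
such that
\begin{equation}
|\hat u(n)|\leqslant\beta(n)\min\Big(1,\frac{4k}{\ell|n|}\Big)^{2k}
\qquad\text{for all }n\in\Z.
\end{equation}
\end{enumerate}
\end{Le}

Lemmas~\ref{transport} and~\ref{puncture} are proved in Section~\ref{tech}.

\section{The example}\label{Con}

In Subsection~\ref{C1} we define the two factors and their Cantor-type sets. In
Subsection~\ref{C2} we estimate the change made at one step.

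\subsection{Construction}\label{C1}

\subsubsection{The factors}

Fix an integer $L_1\geqslant\max(C_0,100)$; it will be taken large. For
$s\geqslant1$ define
\begin{equation}\label{param}
B_s=L_s^{L_s},\qquad L_{s+1}=B_s^{\,s+5},\qquad \rho_s=B_s^{-3},\qquad
Z_s=\frac{2\pi}{L_s}\Z\subset\T,
\end{equation}
and put $\rho_0=1$. Note that $L_{s+1}\geqslant B_s^6$.

We start with
\begin{equation}
u_1(x)=1-\cos L_1x,\qquad v_0(y)=1.
\end{equation}
Suppose that $u_s$ and $v_{s-1}$ are given. At step $s$ we set $k=L_{s+1}$ and define
two new functions:
\begin{enumerate}[1)]
\item $v_s$ is obtained from $u_s$ by Lemma~\ref{transport} with $L=L_s$ and
$\rho=\rho_s$;
\item $u_{s+1}$ is obtained from $v_{s-1}$ by Lemma~\ref{puncture} with
$\ell=\rho_{s-1}/4$.
\end{enumerate}
Functions with odd indices depend on $x$, and those with even indices depend on $y$.
The successive versions of the two factors are
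\begin{equation}\label{chains}
u_1,\ v_1,\ u_3,\ v_3,\ \dots\qquad\text{and}\qquad v_0,\ u_2,\ v_2,\ u_4,\ \dots
\end{equation}
All these functions are real. Their current product is
\begin{equation}
F_s(x,y)=
\begin{cases}
u_s(x)\,v_{s-1}(y), & s\text{ odd},\\
v_{s-1}(x)\,u_s(y), & s\text{ even}.
\end{cases}
\end{equation}
For odd $s$ we have
\begin{equation}\label{incr}
(F_{s+1}-F_s)(x,y)=(v_s-u_s)(x)\,u_{s+1}(y)+u_s(x)\,(u_{s+1}-v_{s-1})(y).
\end{equation}
For even $s$ the same formula holds with $x$ and $y$ interchanged on the right.

\begin{St}\label{norms}
For every $s\geqslant1$, the function $u_s$ vanishes on $Z_s$, and
\begin{equation}
\|u_s\|_*\leqslant B_s,\qquad \|v_{s-1}\|_*\leqslant B_s,\qquad
\|u_{s+1}\|\leqslant2B_s.
\end{equation}
\end{St}

\begin{proof}
The vanishing holds by construction. The first two bounds are true for $s=1$, since
$\|u_1\|_*=L_1+2$. Assume them for some $s$, and let $k=L_{s+1}$. Lemma~\ref{puncture}
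gives $\|u_{s+1}\|\leqslant2B_s$ and
$\|u_{s+1}\|_*\leqslant(k+2)B_s\leqslant k^k=B_{s+1}$. Since
$C_0/\rho_s\leqslant B_s^4$, Lemma~\ref{transport} gives
\begin{equation}
\|v_s\|_*\leqslant B_s^{4k+9}\leqslant B_s^{6k}\leqslant k^k=B_{s+1}.\qedhere
\end{equation}
\end{proof}

\subsubsection{The Cantor-type sets}

For $s\geqslant1$ put
\begin{equation}
U_s=\{t\in\T\mid\dist(t,Z_s)\leqslant\rho_s\},\qquad E_s=\supp u_s\setminus U_s,
\end{equation}
and define
\begin{equation}
X=\bigcap_{s\text{ odd}}U_s,\qquad Y=\bigcap_{s\text{ even}}U_s.
\end{equation}
The set $U_s$ consists of $L_s$ closed arcs of length $2L_s^{-3L_s}$. Therefore $X$
and $Y$ are compact sets of Hausdorff dimension zero.

\begin{St}\label{supports}
Let $s\geqslant1$.
\begin{enumerate}[1.]
\item If $t\notin E_s$, then $|u_s(t)|\leqslant B_s^{-2}$.
\item If $j>s$ and $j-s$ is even, then $\supp u_j\subset U_s$. In particular,
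$E_j\subset U_s$ and $E_j\cap E_s=\varnothing$.
\end{enumerate}
\end{St}

\begin{proof}
If $t\notin E_s$, then either $u_s(t)=0$, or $t$ is within $\rho_s$ of a zero of
$u_s$. In the second case $|u_s(t)|\leqslant\rho_s\|u_s\|_*\leqslant B_s^{-2}$ by
\eqref{basic}. This proves item 1.

The support of $v_s$ lies within $\rho_s/4$ of $Z_s$, and the support of $u_{s+2}$
lies within $\rho_s/4$ of $\supp v_s$. So $\supp u_{s+2}$ lies within $\rho_s/2$ of
$Z_s$. For every $j\geqslant1$, the support of $u_{j+2}$ lies within
$\pi/L_j+\rho_j+\rho_j/4\leqslant5/L_j$ of $\supp u_j$. The total displacement after
$u_{s+2}$ is thus at most
\begin{equation}
\sum_{j\geqslant s+2}\frac5{L_j}\leqslant\frac{10}{L_{s+1}}
\leqslant10B_s^{-6}\leqslant\frac{\rho_s}2.
\end{equation}
This proves item 2.
\end{proof}

\begin{Def}
A point $(x,y)$ is $s$-regular if $x\notin E_j$ for all odd $j\geqslant s$ and
$y\notin E_j$ for all even $j\geqslant s$.
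\end{Def}

\begin{Cor}\label{regular}
Every point of $\T^2$ is $s$-regular for all large $s$. Every point of
$(\T\setminus X)\times(\T\setminus Y)$ has a neighborhood all of whose points are
$s$-regular for one and the same $s$.
\end{Cor}

\begin{proof}
By Proposition~\ref{supports}, a point of $\T$ belongs to at most one $E_j$ with $j$
odd and to at most one with $j$ even. If $x\notin X$, then a neighborhood of $x$ is
disjoint from some $U_s$ with $s$ odd, and hence from all $E_j$ with odd $j>s$. The
same applies to $y\notin Y$.
\end{proof}

\subsection{Estimation of the example}\label{C2}

Throughout this subsection $k=L_{s+1}$, so that $k^{-1/2}\leqslant B_s^{-3}$.

\begin{Le}\label{coef}
If $s\geqslant1$ and $|n|\leqslant L_{s+1}/2$, then
\begin{equation}
|\hat v_s(n)-\hat u_s(n)|+|\hat u_{s+1}(n)-\hat v_{s-1}(n)|\lesssim B_s^{-2}.
\end{equation}
\end{Le}

\begin{proof}
We have $e\pi|n|/(kL_s)\leqslant1/2$. By item 3 of Lemma~\ref{transport}, the first
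term is at most $k^{-1/2}B_s+C_0B_s^7\,2^{-k}\lesssim B_s^{-2}$. By item 3 of
Lemma~\ref{puncture}, the second is at most $4k^{-1/2}B_s\leqslant4B_s^{-2}$.
\end{proof}

\begin{Cor}\label{limit}
The Fourier coefficients of the two sequences in \eqref{chains} converge to limits
$a_m$ and $b_n$ respectively. In particular, $\hat F_s(m,n)\to a_mb_n$. For
$|m|,|n|\leqslant L_2/2$ we have
\begin{equation}\label{close}
|a_m-\hat u_1(m)|+|b_n-\hat v_0(n)|\lesssim B_1^{-2}.
\end{equation}
\end{Cor}

\begin{proof}
Sum the estimates of Lemma~\ref{coef} over $s$.
\end{proof}

The next lemma is the main estimate. It says that at step $s$ each of the two
changes is hidden by the other factor.

\begin{Le}\label{bracket}
For every $\theta\in(0,1)$ there is $s(\theta)$ such that for $s\geqslant s(\theta)$
\begin{align}
[\,u_{s+1}-v_{s-1},\ u_s\,]_\theta&\lesssim B_s^{-1},\label{br1}\\
[\,v_s-u_s,\ u_{s+1}\,]_\theta&\lesssim B_s^{-1}.\label{br2}
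\end{align}
\end{Le}

\begin{proof}
The left-hand side of \eqref{br1} is the sum of
$|\hat u_{s+1}(n)-\hat v_{s-1}(n)|\,|\hat u_s(m)|$ over
$|n|\leqslant\Phi_\theta(|m|)$. By item 3 of Lemma~\ref{puncture}, the terms with
$|n|\leqslant k/2$ contribute at most $4k^{-1/2}B_s^2$. In the remaining terms
$|m|\geqslant\sqrt k/2$, by \eqref{phi2}. Since $\|u_{s+1}-v_{s-1}\|\leqslant3B_s$,
inequality \eqref{basic} shows that they contribute at most $6k^{-1/2}B_s^2$. This
proves \eqref{br1}.

We turn to \eqref{br2}. Take $\gamma$ and $\alpha$ from Lemma~\ref{transport} applied
to $u_s$, and $\beta$ from Lemma~\ref{puncture} applied to $v_{s-1}$. Then
\begin{equation}
\sum\gamma(m)\leqslant B_s^{-2},\qquad \sum\alpha(m)\leqslant C_0B_s^7,\qquad
\sum\beta(n)\leqslant2B_s.
\end{equation}
Put $N_0=16k/\rho_{s-1}$; this is the number $4k/\ell$ in item 4 of
Lemma~\ref{puncture}. Using \eqref{phi1}, we get
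\begin{equation}\label{key}
\begin{aligned}
[\,v_s-u_s,\ u_{s+1}\,]_\theta
&\leqslant B_s^{-2}\|u_{s+1}\|
+\sum_{|m|\leqslant\Phi_\theta(|n|)}\alpha(m)\beta(n)
\bigg(\frac{e\pi|m|}{kL_s}\min\Big(1,\frac{N_0}{|n|}\Big)^2\bigg)^k\\
&\leqslant2B_s^{-1}+2C_0B_s^8\,\kappa_s^{\,k},
\end{aligned}
\end{equation}
where
\begin{equation}
\kappa_s=\frac{e\pi\,\Phi_\theta(N_0)}{kL_s}
=\frac{16e\pi\log^\theta(N_0+e)}{\rho_{s-1}L_s}.
\end{equation}
Let $s\geqslant2$. By \eqref{param}, $\rho_{s-1}=L_s^{-3/(s+4)}$. Hence
$N_0+e\leqslant L_{s+1}^2$, and $\log(N_0+e)\leqslant2(s+5)L_s\log L_s$. The sequence
$L_s$ grows faster than exponentially, so
\begin{equation}\label{kappa}
\kappa_s\lesssim\big((s+5)L_s\log L_s\big)^\theta\,L_s^{-1+\frac3{s+4}}
=L_s^{\theta-1+o(1)}\qquad\text{as }s\to\infty.
\end{equation}
Since $\theta<1$, we have $\kappa_s\leqslant1/2$ for $s\geqslant s(\theta)$. As
$k\geqslant B_s^6$, it follows that $B_s^8\kappa_s^k\lesssim B_s^{-1}$. Together with
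\eqref{key}, this proves \eqref{br2}.
\end{proof}

\begin{Cor}\label{step}
Let $s\geqslant s(\theta)$. Then
\begin{equation}\label{step1}
\sum_{(m,n)\in\Gamma_\theta}|\hat F_{s+1}(m,n)-\hat F_s(m,n)|\lesssim B_s^{-1}.
\end{equation}
If $(x,y)$ is $s$-regular, then $|F_s(x,y)|\leqslant B_s^{-1}$, and for all
$M,N\geqslant0$ with $(M,N)\in\Gamma_\theta$
\begin{equation}\label{step2}
|S_{M,N}(F_{s+1}-F_s)(x,y)|\lesssim B_s^{-1}.
\end{equation}
\end{Cor}

\begin{proof}
The set $\Gamma_\theta$ is symmetric in the two coordinates, so we may assume that
$s$ is odd. By \eqref{incr}, the sum in \eqref{step1} does not exceed the sum of the
left-hand sides of \eqref{br1} and \eqref{br2}.

Let $(x,y)$ be $s$-regular. Then $x\notin E_s$ and $y\notin E_{s+1}$, and
Proposition~\ref{supports} gives
\begin{equation}
|u_s(x)|\leqslant B_s^{-2},\qquad |u_{s+1}(y)|\leqslant B_{s+1}^{-2}.
\end{equation}
In particular, $|F_s(x,y)|\leqslant B_s^{-2}\|v_{s-1}\|\leqslant B_s^{-1}$. Apply
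Lemma~\ref{hide} to the first term of \eqref{incr} using $M\leqslant\Phi_\theta(N)$,
and to the second term using $N\leqslant\Phi_\theta(M)$. We obtain
\begin{equation}
\begin{aligned}
|S_{M,N}(F_{s+1}-F_s)(x,y)|
\leqslant{}&[\,v_s-u_s,\ u_{s+1}\,]_\theta+\|v_s-u_s\|\,|u_{s+1}(y)|\\
&+[\,u_{s+1}-v_{s-1},\ u_s\,]_\theta+\|u_{s+1}-v_{s-1}\|\,|u_s(x)|.
\end{aligned}
\end{equation}
Here $\|v_s-u_s\|\leqslant2B_{s+1}$ and $\|u_{s+1}-v_{s-1}\|\leqslant3B_s$. So
\eqref{step2} follows from Lemma~\ref{bracket}.
\end{proof}

\section{Proofs of Theorems~\ref{square}, \ref{main} and~\ref{flat}}\label{Pro}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $a_m$ and $b_n$ from Corollary~\ref{limit}. They do not depend on $\theta$. The
functions in \eqref{chains} are real, so $a_{-m}=\overline{a_m}$ and
$b_{-n}=\overline{b_n}$. Since $\hat u_1(0)=\hat v_0(0)=1$, estimate \eqref{close}
shows that $a_0b_0\neq0$ if $L_1$ is large enough.

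Fix $\theta\in(0,1)$. A partial sum involves finitely many coefficients, and therefore
$S_{M,N}(x,y)=\lim_{j\to\infty}S_{M,N}F_j(x,y)$. Let $s\geqslant s(\theta)$, and let
$(x,y)$ be $s$-regular. This point is $j$-regular for every $j\geqslant s$. Summing
\eqref{step2} over $j\geqslant s$, we get for $(M,N)\in\Gamma_\theta$
\begin{equation}
|S_{M,N}(x,y)-S_{M,N}F_s(x,y)|\lesssim\sum_{j\geqslant s}B_j^{-1}\lesssim B_s^{-1}.
\end{equation}
Since $|F_s(x,y)|\leqslant B_s^{-1}$, it follows that
\begin{equation}\label{final}
|S_{M,N}(x,y)|\lesssim B_s^{-1}+\sup_{\T^2}|S_{M,N}F_s-F_s|.
\end{equation}
The function $F_s$ is smooth, so the last term tends to zero as
$\min(M,N)\to\infty$. By Corollary~\ref{regular}, for a given point we may take $s$
arbitrarily large in \eqref{final}. This proves item 1. The second part of
Corollary~\ref{regular} gives item 2 in the same way.

Finally, the Fourier series of $F_{s(\theta)}$ converges absolutely. Summing
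\eqref{step1} over $s\geqslant s(\theta)$ proves item 3.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{square}]
For each $R\geqslant1$, all sufficiently large pairs $(M,N)$ with
$R^{-1}\leqslant M/N\leqslant R$ belong to $\Gamma_{1/2}$. So for $d=2$ the claim
follows from Theorem~\ref{main}. For $d\geqslant3$, regard the same series as a series
on $\T^d$ that does not depend on the last $d-2$ variables.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{flat}]
The sum over $t\Pi$ equals $S_{\lfloor\alpha t\rfloor,\lfloor\beta t\rfloor}(x,y)$. It
tends to zero by item 1 of Theorem~\ref{main}. Both $\Omega$ and $\Pi$ contain a disc
of some radius $r>0$ centered at the origin. Thus every lattice point $(m,n)$ in the
symmetric difference of $t\Omega$ and $t\Pi$ satisfies
\begin{equation}
\delta<|n/m|<\delta^{-1},\qquad m^2+n^2\geqslant r^2t^2.
\end{equation}
For large $t$ all such points lie in $\Gamma_{1/2}$. By item 3 of
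Theorem~\ref{main}, the sum of $|c_{m,n}|$ over them tends to zero.
\end{proof}

\section{Proofs of the technical lemmas}\label{tech}

\subsection*{Proof of Lemma~\ref{transport}}

Let $J=\lceil16\pi/\rho\rceil$ and $x_j=2\pi j/J$ for $1\leqslant j\leqslant J$. Fix
once and for all a real function $\chi\in C_0^\infty(-1,1)$ whose integer translates
sum to $1$. Let $\chi_j$ be the $2\pi$-periodization of $\chi(J(x-x_j)/2\pi)$. These
functions form a partition of unity on $\T$, and $\supp\chi_j$ lies within
$2\pi/J\leqslant\rho/8$ of $x_j$. Since
$|\hat\chi_j(n)|\lesssim J^{-1}(1+|n|/J)^{-3}$, we have $\|\chi_j\|_*\lesssim J$. Put
\begin{equation}
\alpha(m)=\sum_{j=1}^J|\widehat{\chi_ju}(m)|.
\end{equation}
By submultiplicativity, for an absolute constant $C_1$,
\begin{equation}\label{alpha}
\sum_m(1+|m|)\alpha(m)=\sum_{j=1}^J\|\chi_ju\|_*\leqslant C_1\rho^{-2}\|u\|_*.
\end{equation}

Write $K=K_{k,\rho/8}$ and $g_j=K(\chi_ju)$, so that $\sum_jg_j=Ku$. Choose real
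numbers $h_j$ with $|h_j|\leqslant\pi/L$ and $x_j+h_j\in\frac{2\pi}L\Z$. Define
\begin{equation}
v(x)=\sum_{j=1}^J\ \sum_{\nu=0}^{k-1}\frac{h_j^\nu}{\nu!}\,g_j^{(\nu)}(x-h_j).
\end{equation}
The inner sum is the Taylor approximation to $g_j(x)$ based at $x-h_j$. The function
$v$ is real if $u$ is real.

\textbf{Item 1.} The support of $g_j$ lies within $\rho/4$ of $x_j$ and within
$\rho/8$ of $\supp u$. The $j$-th inner sum is supported in $\supp g_j+h_j$. This
gives both claims.

\textbf{Item 3.} We have
\begin{equation}
\hat v(m)=\sum_{j=1}^J\hat g_j(m)\,e^{-imh_j}\sum_{\nu=0}^{k-1}\frac{(imh_j)^\nu}{\nu!}.
\end{equation}
By Taylor's formula, for all real $z$,
\begin{equation}
\bigg|e^{-iz}\sum_{\nu=0}^{k-1}\frac{(iz)^\nu}{\nu!}-1\bigg|
\leqslant\frac{|z|^k}{k!}\leqslant\Big(\frac{e|z|}{k}\Big)^k.
\end{equation}
Consequently,
\begin{equation}\label{taylor}
|\hat v(m)-\widehat{Ku}(m)|
\leqslant\alpha(m)\,|\sigma_{k,\rho/8}(m)|\Big(\frac{e\pi|m|}{kL}\Big)^k.
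\end{equation}
Set $\gamma(m)=|\widehat{Ku}(m)-\hat u(m)|$. Item 3 now follows from \eqref{approx},
\eqref{alpha} and the bound $|\sigma_{k,\rho/8}|\leqslant1$, for any
$C_0\geqslant C_1$.

\textbf{Item 2.} By \eqref{sigma}, the right-hand side of \eqref{taylor} is at most
$\alpha(m)(8e\pi/\rho)^k$. Hence
\begin{equation}
\|v\|_*\leqslant\|Ku\|_*+C_1\rho^{-2}\Big(\frac{8e\pi}{\rho}\Big)^k\|u\|_*
\leqslant\Big(\frac{C_0}{\rho}\Big)^{k+2}\|u\|_*
\end{equation}
with $C_0=\max(8e\pi,\,C_1+1)$.\qed

\subsection*{Proof of Lemma~\ref{puncture}}

Write $g=K_{2k,\ell}v$, so that $|\hat g(n)|\leqslant|\hat v(n)|$.

\textbf{Items 1 and 2} follow from the definition of $u$ and the equalities
$\|1-\cos ky\|=2$ and $\|1-\cos ky\|_*=k+2$.

\textbf{Item 3.} We have
\begin{equation}
u-v=(1-\cos ky)(g-v)-v\cos ky.
\end{equation}
By \eqref{approx}, the first term has norm $\|\cdot\|$ at most $2k^{-1/2}\|v\|_*$. The
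$n$-th Fourier coefficient of $v\cos ky$ is $\frac12(\hat v(n-k)+\hat v(n+k))$. If
$|n|\leqslant k/2$, then $|n\pm k|\geqslant k/2$. By \eqref{basic}, the absolute values
of these coefficients sum to at most $2k^{-1}\|v\|_*$.

\textbf{Item 4.} We have
$\hat u(n)=\hat g(n)-\frac12\hat g(n-k)-\frac12\hat g(n+k)$. Put
\begin{equation}
\beta(n)=|\hat v(n)|+\tfrac12|\hat v(n-k)|+\tfrac12|\hat v(n+k)|.
\end{equation}
Then $\sum\beta(n)=2\|v\|$ and $|\hat u(n)|\leqslant\beta(n)$. This settles the case
$|n|\leqslant4k/\ell$. If $|n|>4k/\ell$, then each $n'\in\{n,n-k,n+k\}$ satisfies
$|n'|\geqslant|n|/2$, and \eqref{sigma} gives
\begin{equation}
|\sigma_{2k,\ell}(n')|\leqslant\Big(\frac{2k}{\ell|n'|}\Big)^{2k}
\leqslant\Big(\frac{4k}{\ell|n|}\Big)^{2k}.
\end{equation}
This completes the proof.\qed

\section{Generalizations and open questions}\label{Gen}

Uniqueness also fails for triangular partial sums.

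\begin{Cor}
There is a non-zero double trigonometric series whose partial sums over
$|m|+|n|\leqslant N$ tend to zero at every point.
\end{Cor}

\begin{proof}
Consider the series $\sum a_mb_n\,e^{i((m+n)x+(m-n)y)}$. Since
$|m+n|+|m-n|=2\max(|m|,|n|)$, its triangular partial sum of order $N$ equals
$S_{\lfloor N/2\rfloor,\lfloor N/2\rfloor}(x+y,x-y)$.
\end{proof}

Moreover, the sum of a series determines none of its coefficients.

\begin{Th}
Let $A\subset\Z^2$ be finite. Any family of complex numbers $(c_{m,n})_{(m,n)\in A}$
can be extended to the coefficients of a series that satisfies item 1 of
Theorem~\ref{main} for every $\theta\in(0,1)$.
\end{Th}

\begin{proof}
The series with this convergence property form a vector space. It suffices to show
that its projection onto $\mathbb C^A$ is dense, because a dense subspace of
$\mathbb C^A$ is the whole space.

The proof of convergence used only two properties of the starting functions: $u_1$
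vanishes on $Z_1$, and $\|u_1\|_*,\|v_0\|_*\leqslant B_1$. For $(p,q)\in A$ and large
$L_1$, both hold for
\begin{equation}
u_1(x)=e^{ipx}(1-\cos L_1x),\qquad v_0(y)=e^{iqy}.
\end{equation}
By \eqref{close}, the resulting vector $(a_mb_n)_{(m,n)\in A}$ tends to the basis
vector with index $(p,q)$ as $L_1\to\infty$.
\end{proof}

The transport operation can create very large coefficients near the coordinate axes,
and our argument does not exclude them.

\begin{Que}\label{q1}
Suppose that the series \eqref{series} converges to zero by squares at every point,
and that $c_{m,n}\to0$ as $|m|+|n|\to\infty$. Must all its coefficients vanish?
\end{Que}

Theorems~\ref{rect} and~\ref{main} also leave a gap between them. The restriction
$\theta<1$ is essential for us only in \eqref{kappa}, and we do not know whether it is
necessary.

\begin{Que}
For which increasing functions $\Phi$ is there a non-zero series such that
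$S_{M,N}\to0$ at every point as $\min(M,N)\to\infty$ with $M\leqslant\Phi(N)$ and
$N\leqslant\Phi(M)$? Is there one for $\Phi(t)=t\log(t+e)$?
\end{Que}

\begin{thebibliography}{99}

\bibitem{Ash} J.~M.~Ash, \emph{A survey of multidimensional generalizations of
Cantor's uniqueness theorem for trigonometric series}, in: Recent Advances in Harmonic
Analysis and Applications, Springer Proc. Math. Stat. 25 (2013), 49--61.

\bibitem{AFR} J.~M.~Ash, C.~Freiling, D.~Rinne, \emph{Uniqueness of rectangularly
convergent trigonometric series}, Ann. of Math. 137 (1993), 145--166.

\bibitem{AWsur} J.~M.~Ash, G.~Wang, \emph{A survey of uniqueness questions in multiple
trigonometric series}, Contemp. Math. 208 (1997), 35--71.

\bibitem{AWcl} J.~M.~Ash, G.~Wang, \emph{One and two dimensional Cantor--Lebesgue type
theorems}, Trans. Amer. Math. Soc. 349 (1997), 1663--1674.

\bibitem{AWe} J.~M.~Ash, G.~V.~Welland, \emph{Convergence, uniqueness, and summability
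of multiple trigonometric series}, Trans. Amer. Math. Soc. 163 (1972), 401--436.

\bibitem{Bou} J.~Bourgain, \emph{Spherical summation and uniqueness of multiple
trigonometric series}, Internat. Math. Res. Notices (1996), no.~3, 93--107.

\bibitem{Can} G.~Cantor, \emph{Beweis, dass eine f\"ur jeden reellen Werth von $x$
durch eine trigonometrische Reihe gegebene Function $f(x)$ sich nur auf eine einzige
Weise in dieser Form darstellen l\"asst}, J. Reine Angew. Math. 72 (1870), 139--142.

\bibitem{Coo} R.~Cooke, \emph{A Cantor--Lebesgue theorem in two dimensions}, Proc.
Amer. Math. Soc. 30 (1971), 547--550.

\bibitem{Dob} N.~Dobronravov, \emph{Uncertainty Principle for distributions with
Fourier transform in $L_{p,q}(\R^d)$}, arXiv:2604.26096 (2026).

\bibitem{Hor} L.~H\"ormander, \emph{The Analysis of Linear Partial Differential
Operators I}, Springer, 1983.

\bibitem{KO} G.~Kozma, A.~Olevskii, \emph{Cantor uniqueness and multiplicity along
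subsequences}, St. Petersburg Math. J. 32 (2021), 261--277.

\bibitem{Plo} M.~G.~Plotnikov, \emph{Uniqueness for multiple Haar series}, Sb. Math.
196 (2005), 243--261.

\bibitem{Sha} V.~L.~Shapiro, \emph{Uniqueness of multiple trigonometric series}, Ann.
of Math. 66 (1957), 467--480.

\bibitem{Tet} Sh.~T.~Tetunashvili, \emph{On some multiple function series and the
solution of the uniqueness problem for Pringsheim convergence of multiple
trigonometric series}, Mat. Sb. 182 (1991), no.~8, 1158--1176.

\end{thebibliography}

\end{document}
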